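\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand\Var{{\mathcal V}}
\newcommand\F{{\mathcal F}}
\newcommand\G{{\mathcal G}}
\DeclareMathOperator\CSP{CSP}
\DeclareMathOperator\Sg{Sg}
\DeclareMathOperator\rk{rk}
\def\compP{\textsf{P}}
\def\compL{\textsf{L}}
\def\compNL{\textsf{NL}}
\def\compNC{\textsf{NC}}

\title[Subpolynomial space for uniform CSP]{Omitting types 1, 2 and 5 implies
subpolynomial space for uniform CSP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

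\begin{abstract}
  \noindent We show that if a locally finite idempotent variety omits the unary,
  affine and semilattice types, then every unsatisfiable binary CSP instance of
  size $s$ over this variety is refuted by a decision tree of depth
  $2^{O(\sqrt{\log s\log\log s})}$. For every other locally finite idempotent
  variety, depth $\Omega(s/\log s)$ is necessary. It follows that the CSP of a
  locally finite idempotent variety of bounded width is \compP-complete or
  solvable in space $s^{o(1)}$. The algorithm is uniform: domains and relations
  are a part of the input, their sizes and arities are unbounded, and no
  operations need to be supplied. The upper bound also holds, without local
  finiteness, for congruence distributive varieties and for $n$-permutable
  congruence meet semidistributive varieties.
\end{abstract}
\maketitle

\section{Introduction}

L. Barto and M. Kozik~\cite{bk-bw} have determined which Constraint Satisfaction
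Problems (CSPs) can be solved by checking local consistency. Some of these
problems, such as Horn satisfiability, are \compP-complete, while others need
very little memory. B. Larose and P. Tesson~\cite{larose-tesson} proved that the
semilattice type of tame congruence theory causes \compP-hardness and
conjectured that nothing else does: a template that omits the unary, affine and
semilattice types should be solvable by linear Datalog~\cite{dalmau}, and so lie
in \compNL. If it is also $n$-permutable, it should be solvable by symmetric
Datalog~\cite{elt}, and so lie in \compL. A. Kazda~\cite{kazda} showed that the
second conjecture follows from the first.

Our aim is to show that the semilattice type is indeed the boundary between
\compP-hardness and small space, and that it remains so when the template is not
fixed. We fix only a locally finite idempotent variety $\Var$ and let each
variable range over any finite member of $\Var$. We prove that if $\Var$ omits
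the three types, then one algorithm decides all these instances in space
$s^{o(1)}$, where $s$ is the size of the input. Behind the algorithm is an
unconditional gap theorem: the depth of the decision trees needed to refute
instances over $\Var$ is either $s^{o(1)}$ or $\Omega(s/\log s)$. For congruence
distributive varieties, and for $n$-permutable meet semidistributive varieties,
we get the upper bound without assuming local finiteness. For example, one
algorithm handles all templates that have a chain of J\'onsson polymorphisms of
a given length.

The closest earlier results give better bounds for smaller classes of fixed
templates. V. Dalmau and A. Krokhin~\cite{dalmau-krokhin} placed templates with
a majority polymorphism in \compNL, and Barto, Kozik and R. Willard~\cite{bkw}
extended this to near unanimity polymorphisms, which covers each fixed
congruence distributive template~\cite{barto-cd}. Dalmau and
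Larose~\cite{dalmau-larose} placed 2-permutable templates of bounded width in
\compL, and Kazda's theorem does the same for $n$-permutable templates that are
solvable by linear Datalog. In these results the number of variables of the
Datalog program depends on the template. We know of no published subpolynomial
space bound for all templates that omit the three types, or even for all
$n$-permutable templates of bounded width. In the uniform setting, bounded width
still gives polynomial time~\cite{barto-collapse,chen-larose}, but already arc
consistency is \compP-complete~\cite{kasif}. L. Kirousis~\cite{kirousis} found
an \compNC{} algorithm for implicational constraints, which are preserved by one
particular majority operation.

The proof has an algebraic and a combinatorial half. In Sections~\ref{secTrees}
and~\ref{secLF} we study instances shaped like trees, in which every value can
be steered towards a fixed solution $z$ along any \emph{one} branch. We show
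that it can then be steered to $z$ along \emph{all} branches at once. In
Section~\ref{secTools} we show that after a few well chosen queries, each
surviving value has a strong influence on only a small set of variables. In
Section~\ref{secFinale} we treat these small sets recursively and unfold the
rest of the instance into a tree to which the algebraic half applies.

We should say what we do not prove. We do not place any problem in \compNL{} or
\compL, so for a single fixed template our bound is weaker than the conjectured
one. Also, our algorithm saves space at the expense of time, and its running
time is not polynomial.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$. Logarithms denoted by $\log$ are binary.
Operations are applied to tuples and to mappings coordinatewise.

\subsection{Algebras and varieties}
All varieties in this paper are \emph{idempotent}, i.e. they satisfy
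$f(x,\dots,x)=x$ for each term $f$. A variety is \emph{locally finite} if its
finitely generated members are finite. We denote by $\Sg(a,b)$ the subuniverse
generated by $a$ and $b$. A \emph{polynomial} is obtained from a term operation
by substituting constants for some variables, and a \emph{retraction} is a unary
polynomial $e$ with $e\circ e=e$.

A variety is \emph{join semidistributive} if congruences of its members satisfy
\[
  \alpha\vee\beta=\alpha\vee\gamma\ \Rightarrow\
  \alpha\vee\beta=\alpha\vee(\beta\wedge\gamma),
\]
and \emph{meet semidistributive} if they satisfy the dual implication. It is
\emph{$n$-permutable} if $\alpha\vee\beta$ is always equal to the product
$\alpha\circ\beta\circ\alpha\circ\cdots$ with $n$ factors.

Tame congruence theory~\cite{hm} assigns one of five types to each covering pair
$\delta\prec\theta$ of congruences of a finite algebra: unary (1), affine (2),
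Boolean (3), lattice (4) or semilattice (5). A variety \emph{omits} a type if
the type occurs in none of its finite members. We will need the following facts.

\begin{enumerate}
  \item[(F1)] A locally finite variety omits types 1 and 2 if and only if it is
    meet semidistributive. It omits types 1, 2 and 5 if and only if it satisfies
    a certain idempotent linear Maltsev condition~\cite[Theorems 9.10 and
    9.11]{hm}.
  \item[(F2)] A locally finite variety that omits type 1 has a \emph{weak near
    unanimity} term, i.e. a term $w$ of arity at least 2 such that
    $w(x,\dots,x,y,x,\dots,x)$ does not depend on the position of
    $y$~\cite{maroti-mckenzie}.
  \item[(F3)] Let $\delta\prec\theta$ be congruences of a finite algebra with
    universe $U$. Then $\theta$ is the transitive closure of the union of
    $\delta$ and the squares of the $\langle\delta,\theta\rangle$-traces. Each
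    trace lies in a $\langle\delta,\theta\rangle$-minimal set, and each minimal
    set is the image of a retraction~\cite[Theorem 2.8, Lemma 2.10]{hm}. If the
    type is 3 or 4 and $U$ is itself a minimal set, then the trace has two
    elements. However we name them $0$ and $1$, the set $\{1\}$ is a
    $\delta$-class and there is a polynomial $p$ such that
    \[
      p(t,1)=p(1,t)=p(t,t)=t \ \text{ for all $t\in U$},\qquad
      (p(0,t),t)\in\delta\ \text{ for all $t\neq 1$};
    \]
    see~\cite[Lemma 4.17]{hm}.
  \item[(F4)] A congruence distributive variety has \emph{directed J\'onsson
    terms}~\cite{kkmm}, i.e. terms $d_1,\dots,d_k$ such that $d_i(x,y,x)=x$ for
    all $i$ and
    \[
      d_1(x,x,y)=x,\qquad d_i(x,y,y)=d_{i+1}(x,x,y)\ \text{ for $i<k$},\qquad
      d_k(x,y,y)=y.
    \]
  \item[(F5)] A meet semidistributive variety that satisfies an idempotent
    Maltsev condition which fails in semilattices is join
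    semidistributive~\cite[Theorem 8.14]{kearnes-kiss}. One such condition is
    $n$-permutability.
\end{enumerate}

\subsection{Uniform Constraint Satisfaction Problem}

\begin{defi}
  An \emph{instance over} a variety $\Var$ consists of a finite set $V$ of
  variables, a nonempty finite algebra $A_v\in\Var$ for each $v\in V$, and a
  list of constraints. A constraint is a tuple $(v_1,\dots,v_k)$ of variables
  together with a subuniverse $R$ of $A_{v_1}\times\dots\times A_{v_k}$. A
  \emph{solution} is a choice of $f(v)\in A_v$ for all $v$ such that
  $(f(v_1),\dots,f(v_k))\in R$ for each constraint.

  The problem $\CSP(\Var)$ asks if an instance over $\Var$ has a solution. The
  input lists the elements of all domains and the tuples of all relations. The
  operations are promised to exist, but they are not given.
\end{defi}

An instance is \emph{binary} if its constraints are relations $R_{vw}\leq
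A_v\times A_w$, one for each pair of variables, where $R_{wv}$ is the converse
of $R_{vw}$ and $R_{vv}$ is equality. Every instance with nonempty relations has
an equivalent \emph{binary encoding}: we add one variable with domain $R$ for
each constraint and tie it to $v_1,\dots,v_k$ by the projections. The encoding
is again an instance over $\Var$, and it can be computed in logarithmic space.

We take the domains of a binary instance to be disjoint and call their elements
\emph{values}, so each value belongs to one variable. The \emph{size} of a
binary instance is the number of its values.

A \emph{closed walk} of length $k$ is a sequence of variables
$v_0,v_1,\dots,v_k=v_0$. A family of nonempty sets $D_v\subseteq A_v$ is
\emph{cycle consistent} if for each closed walk and each $a_0\in D_{v_0}$ there
are $a_i\in D_{v_i}$ with $a_k=a_0$ and $(a_{i-1},a_i)\in R_{v_{i-1}v_i}$ for
all $i\in[k]$. We will use the following form of the bounded width theorem.

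\begin{thm}[M. Kozik~\cite{kozik}; see also~{\cite[Section 5]{zhuk}}]
  \label{thmCycle}
  A binary instance over a meet semidistributive variety that has a cycle
  consistent family of subuniverses has a solution.
\end{thm}

The sets $D_v$ need not be subuniverses, because the subuniverses generated by a
cycle consistent family again form one. Moreover, it suffices to check closed
walks of length at most $|V|$. A longer closed walk is obtained by inserting a
shorter closed walk into another shorter one, so induction applies.

\subsection{Decision trees}
A \emph{decision tree refutation} of an instance adaptively asks for the values
of variables until the answers violate a constraint. We will mostly take the
point of view of the player who answers.

Let $I$ be a binary instance. For a set $\rho$ of values and a value $a$, we
write $\rho+a$ for $\rho\cup\{a\}$. Let $P_0$ consist of all sets of values that
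contain at most one value of each variable and violate no constraint. Let
\[
  P_{t+1}=\{\rho\in P_t\colon \text{for each $v\in V$ there is $a\in A_v$ with
  $\rho+a\in P_t$}\}.
\]
We write $P_t(I)$ when the instance is not clear from the context. Clearly, $I$
has a decision tree refutation of depth at most $t$ if and only if
$\emptyset\notin P_t$. For $I$ unsatisfiable, we call the least such $t$ the
\emph{depth} of $I$. It is at most $|V|$.

\begin{obs}\label{obsP}
  The family $P_t$ is closed under taking subsets. For any $\rho$ and any
  variables $v,w$, the sets $\{a\in A_v\colon\rho+a\in P_t\}$ and
  $\{(a,b)\in A_v\times A_w\colon\rho+a+b\in P_t\}$ are subuniverses.
\end{obs}
\begin{proof}
  Induction on $t$ gives the first claim, and shows that the members of $P_t$
  defined on a given set of variables form a subuniverse of the corresponding
  product. By idempotence, we may then fix the coordinates that $\rho$ assigns.
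\end{proof}

Let us see which varieties cannot have shallow refutations. The following
proposition only combines known results.

\begin{prop}\label{propLower}
  If a locally finite variety $\Var$ admits type 1, 2 or 5, then there are
  unsatisfiable binary instances over $\Var$ of arbitrarily large size $s$ and
  of depth $\Omega(s/\log s)$.
\end{prop}
\begin{proof}
  By~\cite{valeriote} (see also~\cite{larose-tesson}), $\Var$ contains an
  algebra that is term equivalent to a two-element set or to a two-element
  semilattice, or else a nontrivial finite affine algebra. We may use instances
  with constraints of arity at most three, as a query to the binary encoding can
  be simulated by three queries to the original instance.

  In the first two cases, Horn clauses are available as constraints. The
  pebbling formulas of the $N$-vertex graphs from~\cite{ptc} are unsatisfiable
  sets of $O(N)$ Horn clauses with at most three literals, and they need depth
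  $\Omega(N/\log N)$~\cite{urquhart}.

  In the affine case we have the equations $\pm x\pm y\pm z=c$ over a nontrivial
  abelian group, and we argue as in~\cite{lnnw}. Orient a cubic expander on $N$
  vertices, put a variable on each edge, and prescribe the net flow out of each
  vertex so that the prescribed amounts have a nonzero sum. Call a component of
  the graph of unqueried edges \emph{balanced} if its equations, with the
  answers substituted, add up to $0=0$. We can answer so that exactly one
  component is unbalanced and so that, when it splits, the larger part stays
  unbalanced. A violated equation is an unbalanced isolated vertex. Before one
  appears, the unbalanced component has at some point between $N/4$ and $N/2$
  vertices, and the $\Omega(N)$ edges that leave it have all been queried.
\end{proof}

The rest of the paper shows that all the remaining locally finite varieties are
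at the opposite extreme.

\begin{thm}\label{thmMain}
  Let $\Var$ be an idempotent variety that is
  \begin{enumerate}
    \item[(a)] locally finite and omits types 1, 2 and 5, or
    \item[(b)] congruence distributive, or
    \item[(c)] meet semidistributive and $n$-permutable for some $n$.
  \end{enumerate}
  Then every unsatisfiable binary instance over $\Var$ of size $s$ has depth
  $2^{O(\sqrt{\log s\log\log s})}$, and $\CSP(\Var)$ can be decided in
  deterministic space $2^{O(\sqrt{\log s\log\log s})}$ on inputs of length $s$.
  The implied constants depend only on $\Var$.
\end{thm}

\section{Mixing on tree instances}\label{secTrees}

We begin with the algebraic property that the three kinds of varieties in
Theorem~\ref{thmMain} have in common.

\begin{defi}
  A \emph{tree instance} of height $h$ is an instance whose variables are the
  nodes of a rooted tree with all leaves at depth $h$, and which has one
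  constraint $Q_v$ for each inner node $v$. The variables of $Q_v$ are $v$ and
  all children of $v$. The \emph{branching} of the instance is the largest
  number of children of a node.

  A solution $z$ is \emph{attracting} if for each inner node $v$, each $a\in
  A_v$ and each child $w$ of $v$, some tuple in $Q_v$ has $a$ at $v$ and $z(w)$
  at $w$. The instance \emph{mixes to $z$} if each value of the root extends to
  a solution that agrees with $z$ on all leaves.
\end{defi}

If there is an attracting solution, then each value of each node extends to a
solution of the subtree below that node. Note also that if the first $k$ levels
of the instance mix to $z$, then so does the whole instance, since we can follow
$z$ from depth $k$ on.

\begin{defi}
  A variety $\Var$ is \emph{mixing} if there is a constant $c\geq1$ such that
  for all $r\geq2$, each tree instance over $\Var$ with branching at most $r$
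  and height at least $c(\log r)^c$ mixes to each of its attracting solutions.
\end{defi}

The variety of semilattices is not mixing. If each node of a binary tree over
$\{0,1\}$ has to be the maximum of its two children, then the zero solution is
attracting, but a 1 at the root forces a 1 at some leaf.

In cases (b) and (c) of Theorem~\ref{thmMain}, a constant height is enough. The
computation along a path in the next proof is a standard use of J\'onsson terms;
compare~\cite{bk-cd,barto-cd}.

\begin{lem}\label{lemCD}
  Each congruence distributive variety is mixing.
\end{lem}
\begin{proof}
  Let $d_1,\dots,d_k$ be as in (F4) and consider a tree instance of height $k$
  with an attracting solution $z$. Let $u$ be a solution that agrees with $z$ on
  a set $W$ of leaves, and let $v_k,v_{k-1},\dots,v_0$ be the path from the root
  to another leaf. It is enough to find a solution that agrees with $u$ at the
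  root and with $z$ on $W\cup\{v_0\}$.

  For each $i\in[k]$, choose a solution $u_i$ of the subtree rooted at $v_i$
  with $u_i(v_i)=u(v_i)$ and $u_i(v_{i-1})=z(v_{i-1})$. Use the solution
  $d_i(z,u_i,u)$ on $v_i$, on its children, and below all its children other
  than $v_{i-1}$. The $i$-th piece agrees with $d_i(z,u,u)$ at $v_i$ and with
  $d_i(z,z,u)$ at $v_{i-1}$, so by (F4) the pieces fit together. The resulting
  solution agrees with $u$ at $v_k$ and with $z$ at $v_0$. It agrees with $z$ on
  $W$ because $d_i(x,y,x)=x$.
\end{proof}

Kazda~\cite{kazda} uses $n$-permutability to splice solutions of a path
instance. Semidistributivity lets us splice along entire levels of a tree.

\begin{lem}\label{lemPerm}
  Each meet semidistributive $n$-permutable variety is mixing.
\end{lem}
\begin{proof}
  Consider a tree instance of height $n$ with an attracting solution $z$. Its
  solutions form an algebra in the variety. For a node $v$, let $\eta_v$ be the
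  congruence that relates the solutions which agree at $v$.

  Suppose that $v$ has smaller depth than $w$, and let $u$ be any solution. By
  changing $u$ only strictly below the parent of $w$, we get a solution that
  agrees with $u$ at $v$ and with $z$ at $w$. Hence $\eta_v\vee\eta_w$ is the
  full congruence.

  Let $\alpha$ be the meet of the $\eta_v$ over the nodes of odd depth and
  $\beta$ the meet over the nodes of even depth. By (F5), the variety is join
  semidistributive. Thus $\eta_v\vee\beta$ is full for each $v$ of odd depth,
  and so $\alpha\vee\beta$ is full. Given a solution $u$, we therefore get
  solutions $u=u_0,u_1,\dots,u_n=z$ such that $u_{i-1}$ and $u_i$ agree on all
  nodes whose depth has the parity of $i$. The mapping that equals $u_i$ at
  depth $i$ is a solution. It agrees with $u$ at the root and with $z$ on the
  leaves.
\end{proof}

\section{Mixing in locally finite varieties}\label{secLF}

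In this section, $\Var$ is a locally finite variety that omits types 1, 2 and 5,
and $F$ is its (finite) free algebra on the generators $x,y$. We treat the
elements of $F$ also as binary terms. Our plan is to double, again and again,
the number of branches on which we agree with the attracting solution. The first
lemma is the only place where we use the assumption on types.

\begin{lem}\label{lemEscape}
  Let $C$ be a proper subuniverse of $F$ that contains $x$. Then there is a
  $b\in F$ and a ternary term $f$ such that $f(x,b,x)$ and $f(x,x,b)$ lie in
  $C$, but $f(x,b,b)$ does not.
\end{lem}
\begin{proof}
  Suppose not. Given a term $g(y_0,y_1,\dots,y_k)$, an element $b\in F$ and a
  set $I\subseteq[k]$, let $g_I$ be the result of substituting $b$ for the
  variables indexed by $I$ and $x$ for all others. By our assumption, the family
  of sets $I$ with $g_I\in C$ is closed under disjoint unions. Therefore
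  \begin{equation}\label{eqUnion}
    g_{\{1\}},\dots,g_{\{k\}}\in C\ \Rightarrow\ g_{[k]}\in C.
  \end{equation}

  We first transfer this to polynomials. Choose $b\notin C$ so that
  $D=\Sg(x,b)$ is as small as possible. Then $D=\Sg(x,b')$ for every $b'\in
  D\setminus C$. Let $w$ be the term from (F2). By~\eqref{eqUnion}, the mapping
  $a\mapsto w(a,x,\dots,x)$ sends $D\setminus C$ into itself. We can thus assume
  that $b$ is a periodic point of this mapping, say of period $m$. Compose $w$
  with itself along a complete tree of depth $m$, using distinct variables at
  the leaves. This gives a term $w'(y_1,\dots,y_k)$ with $k\geq 2$ that returns
  $b$ whenever one argument is $b$ and the others are $x$.

  Each binary polynomial $p$ of $D$ has the form $p(y_1,y_2)=g'(y_1,y_2,x,b)$
  for a term $g'$. Applying~\eqref{eqUnion} to the term
  $g'(y_1,y_2,y_0,w'(y_1,\dots,y_k))$, we see that if $p(b,x)$, $p(x,b)$ and
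  $p(x,x)$ lie in $C$, then so does $p(b,b)$. Let $R$ be the set of all pairs
  $(q(x),q(b))$, where $q$ is a unary polynomial of $D$. Substituting $q$ into
  $p$, we get for every binary polynomial $p$ of $D$ and every $(t,t')\in R$
  that
  \begin{equation}\label{eqCorner}
    p(t,t),\ p(t,t'),\ p(t',t)\in C\ \Rightarrow\ p(t',t')\in C.
  \end{equation}

  Next, we find a $c\in C\cap D$ with the following property:
  \begin{itemize}
    \item[$(*)$] If $q$ is a unary polynomial of $D$ and
      $\{q(c),q(b)\}=\{t,t'\}$ with $t\in C$ and $t'\notin C$, then $(t,t')\in
      R$.
  \end{itemize}
  If $R$ contains no pair $(b',c')$ with $b'\notin C$ and $c'\in C$, then $c=x$
  works. If there is such a pair, write $b=g(x,b')$ for a binary term $g$ and
  put $c=g(x,c')\in C$. Then $(b,c)\in R$. Writing $c=g''(x,b)$, we also get
  $(c,b)=(g''(x,b),g''(b,b))\in R$. Since $R$ is closed under unary polynomials,
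  $(*)$ follows.

  Let $E=\Sg(c,b)$. Among the images of retractions of $E$ that meet both $C$
  and its complement, choose a minimal one, $U=e(E)$. We regard $U$ as an
  algebra whose operations are the polynomials of $E$ followed by $e$. Linear
  idempotent identities pass to $U$, so by (F1) only types 3 and 4 occur in $U$.
  The image of a retraction of $U$ is also the image of a retraction of $E$.

  Let $\theta$ be a minimal congruence of $U$ that relates an element of $C$ to
  an element outside of $C$, and let $\delta\prec\theta$. No $\delta$-class
  meets both $C$ and its complement, so by (F3) some trace does. By the choice
  of $U$, the minimal set containing this trace is $U$. Write the trace as
  $\{0,1\}$ with $0\in C$ and $1\notin C$, and take the polynomial $p$ from
  (F3). Some power $e'$ of $t\mapsto p(0,t)$ is a retraction. It sends both $0$
  and $1$ to $0$, so its image is a proper subset of $U$ that meets $C$. Hence
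  $e'(U)\subseteq C$. As $(e'(t),t)\in\delta$ for $t\neq1$, we get
  $U\setminus\{1\}\subseteq C$.

  By idempotence, the pair $(c,b)$ generates the full congruence of $E$. Thus
  $1$ and $0$ are connected by a chain of sets $\{q(c),q(b)\}$, where $q$ ranges
  over unary polynomials of $E$. Applying $e$ to the chain, we find such a set
  of the form $\{t,1\}$ with $t\in U\setminus\{1\}$. By $(*)$, we have $(t,1)\in
  R$. But $p(t,t)=p(t,1)=p(1,t)=t\in C$ while $p(1,1)=1\notin C$, which
  contradicts~\eqref{eqCorner}.
\end{proof}

Put $L_0=\{x\}$ and
\[
  L_{j+1}=\{f(x,y,y)\colon \text{$f$ is a ternary term and }
  f(x,y,x),\,f(x,x,y)\in L_j\}.
\]
By induction, $L_0\subseteq L_1\subseteq\cdots$ are subuniverses of $F$, and
they are closed under substituting any element of $F$ for $y$. Their union $C$
is all of $F$. Otherwise, take $b$ and $f$ from Lemma~\ref{lemEscape}; the term
$f(x,b(x,y_1),b(x,y_2))$ then shows that $f(x,b,b)\in C$, a contradiction. Fix
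an $N$ with $L_N=F$.

\begin{defi}
  For $a,b\in F$, the \emph{rank} $\rk(a,b)$ is the least $j$ such that
  $g(a,b)=b$ for some $g\in L_j$. A \emph{shift} of $(a,b)$ is a pair $(a',b)$
  such that $a'\in\Sg(a,b)$ and $b\notin\Sg(a,a')$. We denote by $\rk^*(a,b)$
  the largest rank of a pair that can be obtained from $(a,b)$ by zero or more
  shifts.
\end{defi}

All ranks are at most $N$, and $\rk(a,b)=0$ only if $a=b$.

\begin{obs}\label{obsRank}
  If $b\in\Sg(a,g(a,b))$ for some $g\in L_j$, then $\rk(a,b)\leq j$. If
  $\Sg(a,b)=\Sg(a,b')$, then $\rk(a,b)=\rk(a,b')$.
\end{obs}
\begin{proof}
  Both claims hold because for $g\in L_j$ and any binary terms $g_1,g_2$, the
  term $g_1(x,g(x,g_2(x,y)))$ lies in $L_j$.
\end{proof}

Let $S$ be the subuniverse of $F^2$ generated by $(x,y)$, $(x,x)$ and $(y,y)$.
It is a reflexive relation. Consequently, if $(c,d)\in S$ and $m\in\Sg(c,d)$,
then $(c,m)$ and $(m,d)$ lie in $S$. The next lemma is the doubling step. Its
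three coordinates will stand for the root and for two groups of branches.

\begin{lem}\label{lemDouble}
  Let $j\geq1$ and let $Q$ be a subuniverse of $F^3$. Assume that whenever
  $(c,d)\in S$ and $\rk^*(c,d)<j$, replacing $d$ by $c$ in the second or in the
  third coordinate of a tuple of $Q$ gives a tuple of $Q$. If $\rk^*(a,b)\leq j$
  and $Q$ contains $(a,x,x)$, $(b,y,x)$ and $(b,x,y)$, then $Q$ contains
  $(b,x,x)$.
\end{lem}
\begin{proof}
  Call $(a,b;c_1,d_1;c_2,d_2)$ a \emph{gap} if $\rk^*(a,b)\leq j$, both pairs
  $(c_i,d_i)$ lie in $S$, and
  \[
    (a,c_1,c_2),\ (b,d_1,c_2),\ (b,c_1,d_2)\in Q,\qquad (b,c_1,c_2)\notin Q.
  \]
  We show that there are no gaps. By the assumption on $Q$, each gap has
  $\rk^*(c_i,d_i)\geq j$ for $i=1,2$. Suppose that gaps exist, and call a gap
  \emph{minimal} if $|\Sg(c_1,d_1)|+|\Sg(c_2,d_2)|$ is as small as possible.

  Consider a minimal gap and a shift $(m,d_1)$ of $(c_1,d_1)$. Write
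  $m=g(c_1,d_1)$ and put $a'=g(a,b)$. We claim that
  \begin{equation}\label{eqShift}
    (a',m,c_2)\in Q,\qquad (b,m,c_2)\notin Q,\qquad \rk^*(a',b)\leq j.
  \end{equation}
  For the first part, apply $g$ to $(a,c_1,c_2)$ and $(b,d_1,c_2)$. For the
  second, note that $Q$ contains no tuple $(b,m',c_2)$ with $m'\in\Sg(c_1,m)$,
  since replacing $d_1$ by $m'$ would give a smaller gap. If $b$ were in
  $\Sg(a,a')$, then $(a,c_1,c_2)$ and $(a',m,c_2)$ would generate such a tuple.
  Thus $(a',b)$ is a shift of $(a,b)$, which gives the third part.

  Applying $g$ to $(b,c_1,d_2)$ and $(b,d_1,c_2)$, we get $(b,m,d_2')\in Q$,
  where $d_2'=g(d_2,c_2)$. By~\eqref{eqShift}, $(a',b;m,d_1;c_2,d_2')$ is a gap.
  Neither of its two subuniverses has grown, so it is a minimal gap and
  $\Sg(c_2,d_2')=\Sg(c_2,d_2)$. By Observation~\ref{obsRank}, we can therefore
  shift the first pair of a minimal gap without changing the rank of the second
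  pair, and symmetrically. Shift the first pair until its rank is at least $j$,
  and then do the same with the second pair. We arrive at a minimal gap in which
  \[
    \rk(c_1,d_1)\geq j\quad\text{and}\quad\rk(c_2,d_2)\geq j.
  \]

  Since $\rk(a,b)\leq j$ in this gap, there is a ternary term $f$ such that
  $f(a,b,b)=b$ and $f(x,y,x),f(x,x,y)\in L_{j-1}$. Applying $f$ to the three
  tuples of the gap gives
  \[
    (b,m_1,m_2)\in Q,\quad\text{where}\quad m_1=f(c_1,d_1,c_1),\quad
    m_2=f(c_2,c_2,d_2).
  \]
  By Observation~\ref{obsRank}, $d_i\notin\Sg(c_i,m_i)$ for $i=1,2$. In
  particular, $(m_1,d_1)$ is a shift of $(c_1,d_1)$, so~\eqref{eqShift} holds
  for $m=m_1$ and a suitable $a'$. Then $(a',b;m_1,d_1;c_2,m_2)$ is a gap. This
  contradicts minimality, because $\Sg(m_1,d_1)\subseteq\Sg(c_1,d_1)$ and
  $\Sg(c_2,m_2)\subsetneq\Sg(c_2,d_2)$.
\end{proof}

\begin{thm}\label{thmLF}
  Each locally finite variety that omits types 1, 2 and 5 is mixing.
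\end{thm}
\begin{proof}
  Fix $r\geq2$ and put $h_0=0$ and $h_j=1+\lceil\log r\rceil\,|F|^3h_{j-1}$. We
  prove the following statement by induction on $j$:
  \begin{quote}
    Let $J$ be a tree instance with branching at most $r$ and height at least
    $h_j$, let $z$ be an attracting solution and $u$ any solution of $J$. If
    $(a,b)\in S$ and $\rk^*(a,b)\leq j$, then $J$ has a solution that agrees
    with $b(z,u)$ at the root and with $a(z,u)$ at all nodes of depth at least
    $h_j$.
  \end{quote}
  Taking $j=N$ and $(a,b)=(x,y)$ then proves the theorem, since $h_N=O((\log
  r)^N)$.

  If $j=0$, then $a=b$ and there is nothing to prove. Let $j\geq1$. As $(a,b)\in
  S$, there is a ternary term $f$ with $a=f(x,x,y)$ and $b=f(y,x,y)$. Let $J'$
  be the restriction of $J$ in which the domain of each node $v$ is generated by
  the elements $f(c,z(v),u(v))$ with $c\in A_v$. Both $z'=a(z,u)$ and $b(z,u)$
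  are solutions of $J'$.

  Moreover, $z'$ is attracting in $J'$. Indeed, let $w$ be a child of $v$. Take
  a tuple of $Q_v$ with $c$ at $v$ and $z(w)$ at $w$, and apply $f$ to it and to
  the tuples given by $z$ and $u$. The result is a tuple of $J'$ with
  $f(c,z(v),u(v))$ at $v$ and $z'(w)$ at $w$. The values of $v$ that have a
  tuple of $J'$ with $z'(w)$ at $w$ form a subuniverse, so all values of $v$ in
  $J'$ have one.

  We work in $J'$ from now on. For a set $W$ of children of the root, let $W[k]$
  be the set of nodes of depth at least $k$ in the subtrees rooted in $W$. Call
  $W$ \emph{$k$-good} if some solution agrees with $b(z,u)$ at the root and with
  $z'$ on $W[k]$. One-element sets are $1$-good because $z'$ is attracting. It
  now suffices to show that the union of two disjoint $k$-good sets $W_1,W_2$ is
  $k'$-good for $k'=k+|F|^3h_{j-1}$, as long as $k'\leq h_j$. After $\lceil\log
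  r\rceil$ rounds of merging, the set of all children is then $h_j$-good.

  Let $u_1$ witness that $W_2$ is $k$-good and let $u_2$ witness that $W_1$ is
  $k$-good. For $0\leq i\leq|F|^3$, put $k_i=k+ih_{j-1}$. Let $Q^i$ be the set
  of all $(g,g_1,g_2)\in F^3$ for which some solution of $J'$ agrees
  \[
    \text{with $g(z,u)$ at the root,}\quad
    \text{with $g_1(z',u_1)$ on $W_1[k_i]$,}\quad
    \text{with $g_2(z',u_2)$ on $W_2[k_i]$.}
  \]
  The sets $Q^0\subseteq Q^1\subseteq\cdots$ are subuniverses of $F^3$. The
  solutions $z'$, $u_1$ and $u_2$ show that $Q^0$ contains $(a,x,x)$, $(b,y,x)$
  and $(b,x,y)$.

  Suppose that $i<|F|^3$, $(g,d,g_2)\in Q^i$, $(c,d)\in S$ and $\rk^*(c,d)<j$.
  Take a solution witnessing $(g,d,g_2)\in Q^i$. For each node of depth $k_i$ in
  $W_1[k_i]$, apply the induction hypothesis to the subtree rooted there, the
  solutions $z',u_1$ and the pair $(c,d)$, and replace our solution on this
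  subtree by the result. This shows that $(g,c,g_2)\in Q^{i+1}$. The same
  argument works for the third coordinate.

  There is an $i<|F|^3$ with $Q^i=Q^{i+1}$. This $Q^i$ satisfies the assumptions
  of Lemma~\ref{lemDouble}, so $(b,x,x)\in Q^i$. Hence $W_1\cup W_2$ is
  $k_i$-good, and thus $k'$-good.
\end{proof}

\section{Sampling and gadgets}\label{secTools}

We now turn to general binary instances. For this section and the next, fix a
variety $\Var$ and a number $s\geq4$, and put $\ell=\lfloor\log s\rfloor+1$. Let
$T(m)$ be the least $t\geq 1$ such that every unsatisfiable binary instance over
$\Var$ with at most $m$ variables and size at most $s$ has depth at most $t$.
The function $T$ is nondecreasing and $T(m)\leq m$ for $m\geq 1$. Let $I$ be a
binary instance over $\Var$ of size at most $s$ whose set of variables $V$ has
$n$ elements.

The first tool is a variant of the exponential weights argument from online
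learning. It produces a list of reference values for each variable, such that
every value which survives a few queries gets along with almost all the
reference values.

\begin{lem}\label{lemSample}
  Let ``$b$ conflicts with $c$'' be any binary relation on the values of $I$,
  and let $\rho\in P_{t+K}$. Then there is a $\rho'\in P_t$ with
  $\rho'\supseteq\rho$, and there are values $a^j_v\in A_v$ for $j\in[K]$ and
  $v\in V$, with the following property: If $b$ conflicts with no member of
  $\rho'$, then $b$ conflicts with $a^j_v$ for at most $n\ell$ pairs $(j,v)$.
\end{lem}
\begin{proof}
  We construct $\rho=\rho^0\subseteq\rho^1\subseteq\dots\subseteq\rho^K=\rho'$
  with $\rho^j\in P_{t+K-j}$. Given $\rho^{j-1}$, choose for each $v$ a value
  $a^j_v\in A_v$ with $\rho^{j-1}+a^j_v\in P_{t+K-j}$. One of these $n$ sets
  will be $\rho^j$. Let $p_j(b)$ be the fraction of the variables $v$ for which
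  $b$ conflicts with $a^j_v$, and let
  \[
    \Phi_j=\sum_b \exp\bigl(p_1(b)+\dots+p_j(b)\bigr),
  \]
  where $b$ ranges over the values that conflict with no member of $\rho^j$.

  If we choose $v$ uniformly at random and put $\rho^j=\rho^{j-1}+a^j_v$, then
  in expectation the contribution of $b$ gets multiplied by
  $(1-p_j(b))\exp(p_j(b))\leq1$. We can thus choose $v$ so that
  $\Phi_j\leq\Phi_{j-1}$. In the end $\Phi_K\leq\Phi_0\leq s$, so each $b$ that
  contributes to $\Phi_K$ satisfies $p_1(b)+\dots+p_K(b)\leq\ln s\leq\ell$.
\end{proof}

The second tool lets us deal with a small set of variables by recursion. A
\emph{pattern} is a finite graph whose vertices are labeled by variables of $I$.
A \emph{realization} of a pattern assigns to each vertex a value of its label,
so that the values of adjacent vertices labeled $v$ and $w$ are related by
$R_{vw}$. The realizations of a pattern form a subuniverse of the product of the
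domains.

\begin{defi}
  Let $\emptyset\neq Z\subsetneq V$. The \emph{gadget} $G(Z)$ is the following
  pattern. For each $v\in Z$ it has one \emph{core} vertex labeled $v$, and the
  core vertices are pairwise adjacent. For each $(v,w)\in Z^2$ and each nonempty
  word $\omega$ of length at most $\ell$ over $V\setminus Z$, it has an
  \emph{exit} $(v,w,\omega)$, labeled by the last letter of $\omega$. This exit
  is adjacent to the core vertices $v$ and $w$, and to all exits $(v,w,\omega')$
  where $\omega'$ is a proper prefix of $\omega$.
\end{defi}

\begin{obs}\label{obsWalk}
  Each closed walk of length at most $n$ that starts at $v\in Z$ is the sequence
  of labels along a closed walk in $G(Z)$ that starts at the core vertex $v$.
  (Walks in a pattern may stay at a vertex.)
\end{obs}
\begin{proof}
  Cut the walk at its visits to $Z$. Consider a piece that goes from $w\in Z$ to
  $w'\in Z$. It has fewer than $2^\ell$ inner entries, all outside of $Z$.
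  Arrange these entries, in their order, into a binary search tree with at most
  $\ell$ levels. Send each entry to the exit $(w,w',\omega)$, where $\omega$
  lists the variables on the path from the root of the search tree to the entry.
  Of two consecutive entries, one is an ancestor of the other, so their images
  are adjacent.
\end{proof}

\begin{lem}\label{lemGadget}
  Let $|Z|\leq m$ and $\pi\in P_{t+\ell+T(m)}$. Then $G(Z)$ has a realization
  $f$ such that $\pi+f(u)\in P_t$ for every vertex $u$. In particular, if $\pi$
  contains a value of the label of $u$, then $f(u)$ is this value.
\end{lem}
\begin{proof}
  Let $I'$ be the binary instance on $Z$ with the domains $\{a\in
  A_v\colon\pi+a\in P_{t+\ell}\}$ and the constraints $\{(a,b)\in A_v\times
  A_w\colon\pi+a+b\in P_{t+\ell}\}$. Its domains are nonempty as $T(m)\geq1$. By
  Observation~\ref{obsP}, it is an instance over $\Var$, and its size is at most
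  $s$. Induction on $j$ shows that if $\sigma$ is a set of values of variables
  from $Z$ and $\pi\cup\sigma\in P_{t+\ell+j}(I)$, then $\sigma\in P_j(I')$.
  Hence $\emptyset\in P_{T(m)}(I')$, and so $I'$ has a solution. We use this
  solution as $f$ on the core.

  For $v,w\in Z$ we now have $\pi+f(v)+f(w)\in P_{t+\ell}$. We choose the values
  of the exits $(v,w,\omega)$ by induction on the length $|\omega|$, so that
  $\pi+f(v)+f(w)$ together with the values of $(v,w,\omega')$ for all nonempty
  prefixes $\omega'$ of $\omega$ lies in $P_{t+\ell-|\omega|}$. The values of
  any two adjacent vertices then lie, together with $\pi$, in a member of $P_t$.
\end{proof}

\section{From trees to general instances}\label{secFinale}

We are ready to set up the recursion. The gadgets will be selected by the
halving method of learning theory~\cite{littlestone}.

\begin{lem}\label{lemStep}
  Let $\Var$ be meet semidistributive and mixing. Then there is a constant $c$,
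  depending only on $\Var$, such that for all integers $M\geq2$ and all
  $n\geq1$ we have
  \[
    T(n)\leq \ell^{\,c}\bigl(M+T(n/M)\bigr).
  \]
\end{lem}
\begin{proof}
  Since $T$ is nondecreasing, it is enough to bound the depth of instances with
  exactly $n$ variables, and we can assume that $n\geq2M$. Put $\Lambda=2\ell$
  and $r=s^{(\ell+3)\Lambda}$. As $\Var$ is mixing and $\log r=O(\ell^3)$, there
  is an $h=\ell^{O(1)}$ such that tree instances of height $h$ and branching at
  most $r$ mix to their attracting solutions. Put
  \[
    K=16\ell M,\qquad \tau=\ell+T(n/M),\qquad t_i=i\Lambda(\tau+1)\quad\text{for
    $0\leq i\leq h$}.
  \]
  Let $I$ be an instance with $n$ variables and size at most $s$ such that
  $\emptyset\in P_{2t_h+hK}$. We will show that $I$ has a solution. This proves
  the lemma, because $2t_h+hK\leq \ell^{O(1)}(M+T(n/M))$.

  \smallskip\noindent\emph{Step 1: Sampling.}
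  We construct $\emptyset=\rho_0\subseteq\rho_1\subseteq\dots\subseteq\rho_h$
  with $\rho_i\in P_{2t_h+(h-i)K}$. To get $\rho_i$, we apply
  Lemma~\ref{lemSample} to $\rho_{i-1}$, declaring that $b$ conflicts with $b'$
  if $\rho_{i-1}+b+b'\notin P_{t_i}$. Let
  \[
    B_i=\{b\colon \rho_i+b\in P_{t_i}\}.
  \]
  Then $B_0\supseteq B_1\supseteq\dots\supseteq B_h$, and each $B_i\cap A_v$ is
  a nonempty subuniverse.

  Let $i\geq1$ and $b\in B_i$. In the $i$-th application of the lemma, $b$
  conflicts with no member of $\rho_i$. Let $X_i(b)$ be the set of variables $v$
  such that $b$ conflicts with $a^j_v$ for at least $K/2$ indices $j$. Then
  $|X_i(b)|\leq 2n\ell/K=n/(8M)$. Let $\F_i$ be the family of all sets
  $X_i(b)\cup X_i(b')$ with $b,b'\in B_i$. It has at most $s^2<2^\Lambda$
  members, each of size at most $n/(4M)$. If $v\notin X_i(b)\cup X_i(b')$, then
  neither $b$ nor $b'$ conflicts with $a^j_v$ for some $j$. In other words,
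  there is an $a\in A_v$ such that
  \begin{equation}\label{eqMiddle}
    \rho_{i-1}+b+a\in P_{t_i}\qquad\text{and}\qquad\rho_{i-1}+a+b'\in P_{t_i}.
  \end{equation}

  \smallskip\noindent\emph{Step 2: Unfolding.}
  For $\G\subseteq\F_i$, let $Z(\G)$ be the set of variables that lie in more
  than half of the members of $\G$. By double counting, $|Z(\G)|\leq n/(2M)$, so
  $|Z(\G)\cup\{w\}|\leq n/M$ for each variable $w$.

  We define a pattern called the \emph{$i$-th layer at $v$}. Start with a single
  active vertex, the \emph{root}, which is labeled $v$ and carries the family
  $\F_i$. Then repeat the following $\Lambda$ times. For each active vertex,
  labeled $w$ and carrying $\G$, take a new copy of the gadget
  $G(Z(\G)\cup\{w\})$ and identify its core vertex $w$ with the active vertex.
  We call this vertex the \emph{entry} of the gadget. The exits of the new
  gadgets become the new active vertices, and an exit labeled $w'$ carries the
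  family $\{X\in\G\colon w'\in X\}$. The vertices that are active after the last
  round are the \emph{ends} of the layer.

  A gadget has at most $s^{\ell+3}$ exits, so a layer has at most $r$ ends. The
  label of an exit is not in $Z(\G)$, so each round at least halves the family.
  Hence each end carries the empty family. This means that if
  $u_0,\dots,u_{\Lambda-1}$ are the entries of the gadgets on the way from the
  root $u_0$ to an end $u_\Lambda$, then
  \begin{equation}\label{eqEscape}
    \text{no member of $\F_i$ contains the labels of all of
    $u_1,\dots,u_\Lambda$.}
  \end{equation}

  Let $\Pi(v)$ be the pattern that we get by taking the $h$-th layer at $v$,
  attaching to each of its ends the $(h-1)$-st layer at the label of that end,
  and so on down to the first layers. The roots and ends of the layers form a
  tree of height $h$, on which we define a tree instance $J(v)$ over $\Var$. A
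  node labeled $w$ at distance $i$ above the leaves has the domain $B_i\cap
  A_w$. The constraint of an inner node consists of those tuples from these
  domains that extend to a realization of the layer rooted at the node.

  \smallskip\noindent\emph{Step 3: An attracting solution.}
  Choose $a\in A_v$ with $\rho_h+a\in P_{2t_h-1}$ as the value of the root of
  $\Pi(v)$. Realize the gadgets of $\Pi(v)$ from the top down by
  Lemma~\ref{lemGadget}, taking for $\pi$ the set $\rho_h$ together with the
  value of the entry. Each gadget lowers the index of $P$ by $\tau$, and
  $2t_h-1-h\Lambda\tau\geq t_h$. Thus all values of this realization lie in
  $B_h$, and it restricts to a solution $z$ of $J(v)$.

  We claim that $z$ is attracting. Consider an $i$-th layer, a value $b\in B_i$
  of its root $u_0$, and an end $u_\Lambda$. Put $b'=z(u_\Lambda)$ and note that
  $b'\in B_h\subseteq B_i$. By~\eqref{eqEscape}, there is a $j\in[\Lambda]$ such
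  that the label of $u_j$ is not in $X_i(b)\cup X_i(b')$. Take a value $a$ of
  this label that satisfies~\eqref{eqMiddle}. Extend the first set
  in~\eqref{eqMiddle} to the labels of $u_1,\dots,u_{j-1}$ and the second set to
  the labels of $u_{j+1},\dots,u_{\Lambda-1}$. We get values
  $b=c_0,c_1,\dots,c_\Lambda=b'$ for $u_0,u_1,\dots,u_\Lambda$, with $c_j=a$,
  such that
  \[
    \rho_{i-1}+c_{k-1}+c_k\in P_{t_i-\Lambda}\qquad\text{for all
    $k\in[\Lambda]$.}
  \]
  (If $j=\Lambda$, then $a=b'$ by~\eqref{eqMiddle}.) Realize the gadget with
  entry $u_{k-1}$ by Lemma~\ref{lemGadget} with $\pi=\rho_{i-1}+c_{k-1}+c_k$.
  This realization sends $u_{k-1}$ to $c_{k-1}$ and $u_k$ to $c_k$, so these
  $\Lambda$ realizations fit together. Realize the remaining gadgets of the
  layer from the top down, taking for $\pi$ the set $\rho_{i-1}$ together with
  the value of the entry. Since $t_i-\Lambda-\Lambda\tau=t_{i-1}$, all ends get
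  values in $B_{i-1}$. We have found a tuple of the constraint with $b$ at $u_0$
  and $z(u_\Lambda)$ at $u_\Lambda$, which proves the claim.

  \smallskip\noindent\emph{Step 4: Cycle consistency.}
  By the choice of $h$, the instance $J(v)$ mixes to $z$. Hence for each
  variable $v$ and each $b\in B_h\cap A_v$ there is a realization $f_b$ of
  $\Pi(v)$ that sends the root to $b$ and all leaves of $J(v)$ \emph{back into}
  $B_h$. Let $D_w$ be the set of all values that the realizations $f_b$, for
  $b\in B_h$, take at vertices labeled $w$. It contains the nonempty set
  $B_h\cap A_w$.

  Each vertex of $\Pi(v)$ other than a leaf of $J(v)$ is a core vertex of some
  gadget. The value $b'$ of a leaf lies in $B_h$, so $f_{b'}$ takes this value
  at its root, which is also a core vertex. Therefore each value in $D_w$ is
  taken by some $f_b$ at a core vertex labeled $w$. By
  Observation~\ref{obsWalk}, the family of the sets $D_w$ satisfies the
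  condition of cycle consistency for all closed walks of length at most $n$.
  Theorem~\ref{thmCycle} and the remarks after it show that $I$ has a solution.
\end{proof}

It only remains to choose $M$.

\begin{thm*}[Theorem~\ref{thmMain} restated]
  Let $\Var$ be an idempotent variety that is locally finite and omits types 1,
  2 and 5, or is congruence distributive, or is meet semidistributive and
  $n$-permutable. Then unsatisfiable binary instances over $\Var$ of size $s$
  have depth $2^{O(\sqrt{\log s\log\log s})}$, and $\CSP(\Var)$ can be decided
  in space $2^{O(\sqrt{\log s\log\log s})}$.
\end{thm*}
\begin{proof}
  In all three cases $\Var$ is meet semidistributive. It is mixing by
  Theorem~\ref{thmLF}, Lemma~\ref{lemCD} or Lemma~\ref{lemPerm}. Let
  $M=2^{\lceil\sqrt{\ell\log\ell}\,\rceil}$ and $k=\lceil\ell/\log M\rceil$. An
  instance of size $s$ has at most $s\leq M^k$ variables, and $T(1)=1$. Using
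  Lemma~\ref{lemStep} $k$ times, we bound its depth by
  \[
    T(M^k)\leq \ell^{\,ck}(kM+1)=2^{O(\sqrt{\ell\log\ell})}.
  \]

  Let $t$ be this bound. To decide an instance of $\CSP(\Var)$, we reject if
  some relation is empty. Otherwise we pass to the binary encoding and accept if
  and only if $\emptyset\in P_t$. We test this by a depth first search that
  follows the definition of $P_t$. The search stores at most $t$ variables and
  values, so it needs space $O(t\log s)$. It never uses the operations of the
  algebras.
\end{proof}

\begin{cor}\label{corDichotomy}
  Let $\Var$ be a locally finite idempotent variety.
  \begin{enumerate}
    \item Unsatisfiable binary instances over $\Var$ of size $s$ have depth
      $s^{o(1)}$ if $\Var$ omits types 1, 2 and 5. Otherwise there are
      arbitrarily large ones of depth $\Omega(s/\log s)$.
    \item Assume that $\Var$ omits types 1 and 2. If it admits type 5, then
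      $\CSP(\Var)$ is \compP-complete. Otherwise $\CSP(\Var)$ can be decided in
      space $s^{o(1)}$.
  \end{enumerate}
\end{cor}
\begin{proof}
  The first part is Theorem~\ref{thmMain} together with
  Proposition~\ref{propLower}. In the second part, $\CSP(\Var)$ is solvable in
  polynomial time by~\cite{barto-collapse}, and type 5 makes it \compP-hard
  by~\cite[Theorem 4.1]{larose-tesson}. The last claim is again
  Theorem~\ref{thmMain}.
\end{proof}

\section{Conclusions}

Corollary~\ref{corDichotomy} draws the line between \compP-hardness and small
space where Larose and Tesson predicted it. Applied to the variety generated by
the idempotent polymorphisms of a finite core of bounded width, it says that the
CSP of the core is \compP-complete if and only if this variety admits the
semilattice type, unless every problem in \compP{} can be decided in space
$s^{o(1)}$. The same conclusion holds for infinite constraint languages with
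explicitly listed relations of unbounded arity, and for domains that grow with
the input.

Apart from Theorem~\ref{thmCycle}, the only property of the variety that
Section~\ref{secFinale} uses is mixing. We do not know if every join
semidistributive variety is mixing. A positive answer would merge the three
cases of Theorem~\ref{thmMain} into one.

We also do not expect our bound to be optimal. The square root in the exponent
comes from Lemma~\ref{lemStep}, in which we pay the full price $T(n/M)$ for each
of the polylogarithmically many gadgets on a branch. It seems likely that most
of these gadgets are easier than the worst case, which suggests the following.

\begin{conj}
  For each locally finite idempotent variety $\Var$ that omits types 1, 2 and 5
  there is a $c$ such that unsatisfiable binary instances over $\Var$ of size
  $s$ have depth $O(\log^c s)$. In particular, $\CSP(\Var)$ can be decided in
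  polylogarithmic space.
\end{conj}

\end{document}
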